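\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{\roman*.}}

\newcommand{\U}{\mathcal{Q}}
\newcommand{\Qw}{\mathcal{Q}_{\omega}}
\newcommand{\Rw}{\mathcal{R}^{\omega}}
\newcommand{\Jw}{\mathcal{J}_{\omega}}
\newcommand{\Nc}{\mathcal{N}_{c}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

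\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Quasidiagonality of stably finite extensions]{Quasidiagonality of stably finite extensions and the UCT for compact ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05}

\begin{document}

\begin{abstract}
We prove the Blackadar--Kirchberg conjecture for every separable nuclear $C^*$-algebra $A$ such that $A$ and all of its ideals with compact primitive ideal space satisfy the UCT, and for every extension with such an ideal $A$ and a separable, nuclear, quasidiagonal UCT quotient. In particular, separable stably finite type I algebras and separable stably finite crossed products $C_0(X)\rtimes\Z^d$ are quasidiagonal and have the $K_0$-embedding property, and a positive solution of the UCT problem would imply the conjecture in full.
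\end{abstract}

\maketitle

\section{Introduction}

There are two classical obstructions to quasidiagonality. One is infiniteness, since quasidiagonal $C^*$-algebras are stably finite. The other is a lack of amenability, as in the reduced $C^*$-algebra of a non-amenable group (see \cite[Section 7.1]{BO} for both). Blackadar and Kirchberg asked whether the first obstruction is the only one among nuclear algebras.

\begin{conjecture}[{\cite[Question 7.3.1]{BK}}]\label{conj:BK}
Every separable, nuclear, stably finite $C^*$-algebra is quasidiagonal.
\end{conjecture}

This has been confirmed for: i) UCT algebras with a faithful trace \cite{TWW}, ii) traceless algebras \cite{Gabe}, iii) type I algebras all of whose quotients are stably finite \cite{Spi}, iv) crossed products by $\Z$ of unital commutative algebras, AF algebras and AH algebras of real rank zero \cite{Pim,Bro,RaS}, and v) algebras of cofinal higher-rank graphs \cite{CHS}. A recent preprint of Lin \cite{Lin} treats simple unital algebras without the UCT. Much less is known about algebras that have some traces but no faithful one. Schafhauser's survey of November 2026 lists the conjecture as open even for type I algebras \cite[Section 2]{Sch3}.

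Extensions are the basic source of such algebras, and they lead to the following special case.

\begin{conjecture}[{\cite{BD}, \cite[Conjecture 1.2]{Mou}}]\label{conj:ext}
Let $0\to A\to E\to B\to 0$ be exact, where $A$ and $B$ are separable, nuclear and quasidiagonal. If $E$ is stably finite, then it is quasidiagonal.
\end{conjecture}

Suppose that $B$ satisfies the UCT. Brown and Dadarlat proved Conjecture \ref{conj:ext} when the index map $K_1(B)\to K_0(A)$ is zero, and they reduced the general case to the \emph{$K_0$-embedding property} of $A$ \cite[Theorem 3.4 and Proposition 4.6]{BD}. The result closest to ours is due to Moutzouris \cite[Theorem 1.3]{Mou}. He proved the conjecture, for such $B$, when $A\otimes\U$ is locally approximated by algebras in a class $\mathcal Y$. Here $\U$ is the universal UHF algebra. The members of $\mathcal Y$ are the finite direct sums of separable ASH algebras and of crossed products $D\rtimes\Z$, where $D$ is a unital, separable, nuclear, quasidiagonal UCT algebra and the action is minimal and preserves a trace.

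We show that no structural assumption on $A$ is needed beyond a form of the UCT. Call an ideal \emph{compact} if its primitive ideal space is compact (not necessarily Hausdorff). Let $\Nc$ be the class of separable nuclear $C^*$-algebras $A$ such that
\begin{enumerate}
\item $A\otimes\U$ satisfies the UCT, and
\item $J\otimes\U$ satisfies the UCT for every compact ideal $J$ of $A$.
\end{enumerate}
These conditions hold if $A$ and its compact ideals satisfy the UCT. A separable nuclear algebra outside $\Nc$ would therefore give a negative solution of the UCT problem.

\begin{theorem}\label{thm:main}
Let
\[
0\longrightarrow A\longrightarrow E\longrightarrow B\longrightarrow 0
\]
be exact, where $A\in\Nc$, the algebra $B$ is separable, nuclear and quasidiagonal, and $B\otimes\U$ satisfies the UCT. Then $E$ is quasidiagonal if and only if it is stably finite.
\end{theorem}

We do not assume that $A$ is quasidiagonal, and the case $B=0$ is already new.

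\begin{corollary}\label{cor:BK}
Every stably finite algebra in $\Nc$ is quasidiagonal and has the $K_0$-embedding property. If all separable nuclear $C^*$-algebras satisfy the UCT, then Conjectures \ref{conj:BK} and \ref{conj:ext} are true.
\end{corollary}

\begin{corollary}\label{cor:examples}
Let $A$ be one of the following:
\begin{enumerate}
\item a separable type I $C^*$-algebra;
\item a crossed product $D\rtimes\Z^d$ by an arbitrary action, where $D$ is separable and is either type I or ASH;
\item the $C^*$-algebra of a countable row-finite higher-rank graph without sources.
\end{enumerate}
If $A$ is stably finite, then it is quasidiagonal and has the $K_0$-embedding property.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} strictly contains \cite[Theorem 1.3]{Mou}; see Corollary \ref{cor:Y} and Example \ref{ex:strict}. The ideals allowed there have only stably finite quotients, whereas ours may have infinite ones.
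\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj:BK} unconditionally, nor under the UCT for the algebra alone. We also make no claim about AF-embeddability, which is known for the algebras in cases i)--iii) above \cite{Sch2,Gabe,Spi}.
\end{remark}

The proof goes as follows. Given a finite set $\F\subset E$ and $\eps>0$, we consider the representations of $E$ that are limits of finite-dimensional $(\F,\eps)$-multiplicative maps. They are exactly the representations that vanish on a certain ideal $J$, and our main observation is that $J$ is always compact. If $J\neq0$ and $E$ is stably finite, then compactness produces a trace on $J$ that vanishes on the image of the index map. From this trace we build approximations of a representation that does not vanish on $J$, which is a contradiction.

Several ingredients come from earlier work. Patching with quasicentral approximate units is Voiculescu's technique \cite{Voi}, and quasidiagonality is described through strong limits of approximate representations in \cite{Shu}. The comparison of nearby quotients by completely positive lifts and dilations is in the spirit of \cite{KP}. The relevance of compact open sets of primitive ideals was shown by Gabe \cite{Gabe}. Trivializing an extension by changing its ideal, and then applying Kasparov's absorption theorem, is the method of \cite{Spi,BD}, and traces that vanish on a subgroup of $K_0$ are used to this end in \cite{Mou}. Lifting along the trace-kernel extension by means of the UCT is due to Schafhauser \cite{Sch1}.

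In Section 2 we recall definitions and give examples of algebras in $\Nc$. In Section 3 we define the obstruction ideal and prove that it is compact. The trace is constructed in Section 4 and lifted to the ultrapower of $\U$ in Section 5. Section 6 contains the proofs of Theorem \ref{thm:main} and its corollaries.

Throughout, ideals are closed and two-sided, $\otimes$ is the minimal tensor product, $\widetilde A$ is $A$ with a new unit adjoined, and ccp stands for contractive completely positive. Hilbert spaces are separable, and representations may be degenerate or zero. For a $C^*$-algebra $D$ we identify the multiplier algebra $\M(D\otimes\K(H))$ with the adjointable operators on the Hilbert module $D\otimes H$, and we write $D\otimes\K(H,H')$ for the compact operators from $D\otimes H$ to $D\otimes H'$. For two maps into $\M(D\otimes\K(H))$, the notation $\phi\equiv\psi$ means that $\phi-\psi$ takes values in $D\otimes\K(H)$. Traces are extended to matrices without normalization.

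\section{Preliminaries and first examples}

We call $A$ \emph{stably finite} if every isometry in $M_n(\widetilde A)$ is unitary, for every $n$.

\begin{definition}
A separable $C^*$-algebra $A$ is \textbf{quasidiagonal} if for every finite $\F\subset A$ and $\eps>0$ there is a ccp map $\phi\colon A\to M_n$ with $\|\phi(ab)-\phi(a)\phi(b)\|<\eps$ and $\|\phi(a)\|>\|a\|-\eps$ for $a,b\in\F$.
\end{definition}

\begin{definition}[{\cite[Definition 4.4]{BD}}]
A separable quasidiagonal $C^*$-algebra $A$ has the \textbf{$K_0$-embedding property} if each subgroup $G\le K_0(A)$ with $G\cap K_0(A)^+=\{0\}$ is sent to zero by some embedding of $A$ into a quasidiagonal $C^*$-algebra.
\end{definition}

An algebra is \emph{locally approximated} by a class if each of its finite subsets lies arbitrarily close to a subalgebra from that class. Among separable nuclear algebras, the UCT of \cite{RS} holds for type I algebras. It is preserved by stable isomorphism, inductive limits, tensoring with $\U$ and crossed products by $\Z$. If it holds for two terms of a short exact sequence, then it holds for the third. For all this see \cite[Sections 22.3 and 23]{Bla}. Moreover, a separable nuclear algebra that is locally approximated by UCT algebras satisfies the UCT \cite[Theorem 1.1]{Dad}.

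If $J$ is separable, then $\Prim(J)$ is second countable. So $J$ is compact if and only if every increasing sequence of ideals with dense union in $J$ is eventually equal to $J$. The zero ideal is compact. Applying the criterion to the ideals generated by the elements $(h-1/n)_+$, we get:
\begin{equation}\label{eq:full}
\begin{gathered}
\text{if $J$ is compact and $h\in J$ is strictly positive,}\\
\text{then $(h-2t)_+$ is full in $J$ for some $t>0$.}
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:perm}
The class $\Nc$ is closed under finite direct sums and stable isomorphism, and $A\in\Nc$ if and only if $A\otimes\U\in\Nc$. A separable algebra that is locally approximated by algebras in $\Nc$ belongs to $\Nc$.
\end{proposition}

\begin{proof}
Compact ideals of a finite direct sum are direct sums of compact ideals. The maps $J\mapsto J\otimes\K$ and $J\mapsto J\otimes\U$ are isomorphisms of ideal lattices, and $\U\otimes\U\cong\U$. This gives the first sentence.

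Let $A$ be separable and locally approximated by algebras in $\Nc$. Then $A$ is nuclear, and $A\otimes\U$ satisfies the UCT by \cite{Dad}. Let $J$ be a compact ideal of $A$. By the same theorem, it suffices to show that $J$ is locally approximated by compact ideals of algebras in $\Nc$.

Take $h$ and $t$ as in \eqref{eq:full}, a finite set $X\subset J$ containing $h$, and $0<\eta<t/3$. Each $x\in X$ is within $\eta$ of a finite sum $\sum_i a_i(h-2t)_+b_i$. Approximating $h$ and all the $a_i,b_i$ closely enough, we find a subalgebra $C\in\Nc$ and $h'\in C_+$ with $\|h-h'\|<\eta$, such that each $x\in X$ is within $2\eta$ of the ideal $J'$ of $C$ generated by $(h'-2t)_+$. Since $\|h'+J\|<2t$, we have $J'\subset J$. Since $\|h'+J'\|<t$, we have
\[
\Prim(J')=\{P\in\Prim(C):\|h'+P\|\ge 2t\},
\]
and sets of this form are compact.
\end{proof}

\begin{proposition}\label{prop:crossed}
Let $\Z^d$ act on a separable nuclear $C^*$-algebra $D$. If all invariant ideals of $D$, including $D$, satisfy the UCT, then $D\rtimes\Z^d\in\Nc$.
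\end{proposition}

\begin{proof}
For each invariant ideal $I$, the algebra $I\rtimes\Z^d$ is an iterated crossed product by $\Z$, so it is nuclear and satisfies the UCT. We show that every compact ideal $J$ of $D\rtimes\Z^d$ has this form. Let $\beta$ be the dual action of $\TT^d$ and take $h,t$ as in \eqref{eq:full}. If $\|\beta_z(h)-h\|<2t$, then $\beta_z((h-2t)_+)\in J$, so $\beta_z(J)\subset J$. These $z$ form a symmetric neighbourhood of the identity in the connected group $\TT^d$. Hence $J$ is $\beta$-invariant. The Fourier coefficients of elements of $J$ then lie in $J\cap D$, and $J=(J\cap D)\rtimes\Z^d$ by Fej\'er's theorem.
\end{proof}

\begin{corollary}\label{cor:Y}
The class $\Nc$ contains the algebras listed in Corollary \ref{cor:examples}. It also contains every separable $A$ such that $A\otimes\U$ is locally approximated by algebras in $\mathcal Y$.
\end{corollary}

\begin{proof}
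Ideals of separable type I or ASH algebras are again type I or ASH, so they satisfy the UCT. Thus these algebras and their crossed products by $\Z^d$ lie in $\Nc$. The graph algebras in question are stably isomorphic to crossed products of AF algebras by $\Z^d$ \cite[Section 5]{KuP}. A minimal action on $D$ has no invariant ideals other than $0$ and $D$, so Proposition \ref{prop:crossed} also covers the crossed products in $\mathcal Y$. Now apply Proposition \ref{prop:perm}.
\end{proof}

\begin{example}\label{ex:strict}
Let $S$ be the unilateral shift and $A=C^*(S\oplus S^*)$. This algebra is type I, so $A\in\Nc$. It is quasidiagonal, because $S\oplus S^*$ is a compact perturbation of a unitary, and it has the Toeplitz algebra as a quotient.

It is not covered by \cite[Theorem 1.3]{Mou}, since the ideals allowed there have only stably finite quotients. Indeed, this property holds for ASH algebras, and it passes to finite direct sums, to locally approximated algebras, and from $A\otimes\U$ to $A$. It remains to check it for a crossed product $C=D\rtimes\Z$ in $\mathcal Y$. If $M$ is a maximal ideal of $C$, then the dual action gives a map $C\to C(\TT,C/M)$, which is injective by minimality. Extending pure states along it, we see that every primitive ideal of $C$ is a translate of $M$. One of these ideals is the kernel of an extremal trace, so every primitive quotient of $C$ has a faithful trace. Hence every quotient of $C$ is stably finite.
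\end{example}

\section{The obstruction to quasidiagonality is a compact ideal}

In this section we fix a separable nuclear $C^*$-algebra $E$, a finite self-adjoint set $\F\subset E$ of contractions, and $\eps>0$. Put $\F_2=\F\cup\F\F$ and $\F_4=\F_2\cup\F_2\F_2$. The \emph{defect} of a map $\phi$ on $E$ is
\[
\df(\phi)=\max_{a,b\in\F}\|\phi(ab)-\phi(a)\phi(b)\|.
\]
If two ccp maps differ by at most $\eta$ on $\F_2$, then their defects differ by at most $3\eta$.

For every representation $\pi\colon E\to\B(H)$ there are finite rank positive contractions $e_m$ that tend strongly to $1$ and asymptotically commute with $\pi(E)$ \cite{Arv}. Put $f_m=(1-e_m^2)^{1/2}$. Then $1-f_m$ has finite rank, $f_m\to0$ strongly, and
\begin{equation}\label{eq:cutoff}
\|e_m\pi(a)e_m+f_m\pi(a)f_m-\pi(a)\|\longrightarrow0\qquad(a\in E).
\end{equation}
We call $(e_m,f_m)$ a \emph{cut-off sequence} for $\pi$.

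\begin{definition}\label{def:approx}
Let $\sigma$ be a representation of $E$. A \textbf{multiple} of $\sigma$ is a representation that is unitarily equivalent to a direct sum of a zero representation and countably many (possibly no) copies of $\sigma$. A \textbf{$\sigma$-model} is a ccp map $\phi\colon E\to\B(K)$ such that $\phi\equiv\sigma'$ for some multiple $\sigma'$ of $\sigma$.

A representation $\pi\colon E\to\B(H)$ is \textbf{$\sigma$-approximable} if for every finite rank projection $P\in\B(H)$, finite set $\G\subset E$ and $\delta>0$, there are a $\sigma$-model $\phi\colon E\to\B(K)$ and an isometry $V\colon PH\to K$ with
\[
\df(\phi)<\eps+\delta\qquad\text{and}\qquad\|V^*\phi(a)V-P\pi(a)P\|<\delta\quad(a\in\G).
\]
\end{definition}

The main case is $\sigma=0$. A $0$-model is just a ccp map into the compact operators.

\begin{lemma}\label{lem:ideal}
There is an ideal $L_\sigma=L_\sigma(\F,\eps)$ of $E$ such that a representation is $\sigma$-approximable if and only if it vanishes on $L_\sigma$. Moreover:
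\begin{enumerate}
\item $L_\sigma\subset L_0\cap\ker\sigma$;
\item if $A$ is an ideal and $E/A$ is quasidiagonal, then $L_0\subset A$;
\item if $L_0(\F,\eps)=0$ for all $\F$ and $\eps$, then $E$ is quasidiagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite direct sum of $\sigma$-models is a $\sigma$-model, and its defect is the largest defect of a summand. So $\sigma$-approximability passes to countable direct sums. It clearly passes to subrepresentations and to approximately unitarily equivalent representations. Let $L_\sigma$ be the intersection of the kernels of all $\sigma$-approximable representations. By separability countably many of them suffice, so some $\sigma$-approximable $\pi$ has kernel $L_\sigma$. Suppose that $\pi'(L_\sigma)=0$. By Voiculescu's theorem \cite[Section 1.7]{BO}, applied to $\widetilde E/L_\sigma$, the infinite repeats of $\pi'\oplus\pi\oplus0$ and of $\pi\oplus0$ are approximately unitarily equivalent. Hence $\pi'$ is $\sigma$-approximable.

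Part (i) holds because $\sigma$ and all $0$-models are $\sigma$-models. For (ii), there are a representation $\pi$ with kernel $A$ and finite rank projections $P_n\nearrow1$ that asymptotically commute with $\pi(E)$ \cite[Theorem 7.2.5]{BO}. The maps $P_n\pi(\cdot)P_n$ show that $\pi$ is $0$-approximable. For (iii), apply Definition \ref{def:approx} to a faithful representation. We get a ccp map $\phi\colon E\to\K(K)$ with $\df(\phi)<2\eps$ and $\|\phi(a)\|>\|a\|-\eps$ for $a\in\F$. These inequalities persist when $\phi$ is compressed to a large finite-dimensional subspace.
\end{proof}

The next lemma replaces the part at infinity of a map by a model. The point is that the new defect is bounded by the maximum of the two defects involved, not by their sum. Errors therefore do not accumulate when the lemma is used repeatedly.

\begin{lemma}\label{lem:patch}
Let $D$ be a unital $C^*$-algebra and $p\in D$ a projection. Let $\rho$ be a representation of $E$ on $H_1$ (possibly $H_1=0$), let $\pi$ be a $\sigma$-approximable representation on an infinite-dimensional space $H_2$, and put $H=H_1\oplus H_2$. Suppose that $\Psi\colon E\to\M(D\otimes\K(H))$ is ccp and $\Psi\equiv(1\otimes\rho)\oplus(p\otimes\pi)$. Then there are ccp maps $\Psi_m\colon E\to\M(D\otimes\K(H))$ such that:
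\begin{enumerate}
\item $\Psi_m\equiv(1\otimes\rho)\oplus(p\otimes\sigma_m)$ for some multiple $\sigma_m$ of $\sigma$;
\item $\Psi_m$ and $\Psi$ have the same compression to $D\otimes H_1$;
\item $\Psi_m(a)\to\Psi(a)$ strictly for all $a\in E$;
\item $\limsup_m\df(\Psi_m)\le\max\{\eps,\df(\Psi)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Definition \ref{def:approx} with projections increasing to $1$, finite sets increasing to a dense subset of $E$, and $\delta\to0$. After adding an infinite-dimensional zero summand to each model, we can extend the isometries to unitaries defined on $H_2$. This gives $\sigma$-models $\phi_n\colon E\to\B(H_2)$ with $\limsup_n\df(\phi_n)\le\eps$ and $\phi_n(a)\to\pi(a)$ weakly for all $a$. The convergence is $*$-strong, since the Schwarz inequality gives
\[
\|\phi_n(a)\xi-\pi(a)\xi\|^2\le\langle\phi_n(a^*a)\xi,\xi\rangle-2\operatorname{Re}\langle\phi_n(a)\xi,\pi(a)\xi\rangle+\|\pi(a)\xi\|^2\longrightarrow0.
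\]
Put
\[
\Lambda=(1\otimes\rho)\oplus(p\otimes\pi),\qquad\Lambda_n=(1\otimes\rho)\oplus(p\otimes\phi_n),\qquad k=\Psi-\Lambda.
\]
Then $k$ takes values in $D\otimes\K(H)$, and $\Lambda_n(a)\to\Lambda(a)$ strictly.

\smallskip\noindent\textbf{Claim.} $\limsup_n\df(\Lambda_n+k)\le\max\{\eps,\df(\Psi)\}$.

\smallskip
For $a,b\in\F$ we have $(\Lambda_n+k)(ab)-(\Lambda_n+k)(a)(\Lambda_n+k)(b)=y_n+z_n$, where
\begin{align*}
y_n&=\Lambda_n(ab)-\Lambda_n(a)\Lambda_n(b),\\
z_n&=k(ab)-k(a)k(b)-\Lambda_n(a)k(b)-k(a)\Lambda_n(b).
\end{align*}
Here $y_n\to0$ strictly and $\limsup_n\|y_n\|\le\eps$, while $z_n$ converges in norm to the element $z=\Psi(ab)-\Psi(a)\Psi(b)$ of $D\otimes\K(H)$. For each projection $R\in1\otimes\K(H)$ we have $\|y_n-(1-R)y_n(1-R)\|\to0$. Therefore
\[
\limsup_n\|y_n+z_n\|\le\max\{\eps,\|RzR\|\}+\|z-RzR\|.
\]
Letting $R$ increase to $1$ proves the claim.

\smallskip
It remains to approximate $\Lambda_n+k$ by ccp maps. Let $(e_m,f_m)$ be a cut-off sequence for $\pi$. Put $\hat e_m=1\otimes(1\oplus e_m)$ and $\hat f_m=1\otimes(0\oplus f_m)$. Since $\hat e_m^2+\hat f_m^2=1$, the maps
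\[
\Psi_{m,n}=\hat e_m\Psi\hat e_m+\hat f_m\Lambda_n\hat f_m
\]
are ccp, and they satisfy (ii). We have
\begin{align*}
\Psi_{m,n}-(\Lambda_n+k)={}&\big[\hat e_m\Lambda\hat e_m+\hat f_m\Lambda\hat f_m-\Lambda\big]+\big[\hat e_mk\hat e_m-k\big]\\
&+\big[\hat f_m(\Lambda_n-\Lambda)\hat f_m-(\Lambda_n-\Lambda)\big].
\end{align*}
All three brackets take values in $D\otimes\K(H)$, so (i) holds for $\Psi_{m,n}$. The first two tend to zero in point-norm as $m\to\infty$. For fixed $m$ the third does so as $n\to\infty$, because $1-f_m$ has finite rank. Since $E$ is separable, we can choose $n(m)\to\infty$ so that $\Psi_m=\Psi_{m,n(m)}$ satisfies $\|\Psi_m(a)-\Lambda_{n(m)}(a)-k(a)\|\to0$ for all $a$. Now (iii) is clear and (iv) follows from the claim.
\end{proof}

\begin{proposition}\label{prop:compact}
For every representation $\sigma$, the ideal $L_\sigma$ is compact.
\end{proposition}

\begin{proof}
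Write $L=L_\sigma$, and let $I_1\subset I_2\subset\cdots$ be ideals with dense union in $L$. Choose $\eta>0$ with $\eta+\sqrt{3\eta}<\eps/3$. By the Choi--Effros theorem \cite{CE} there is a ccp lift $s\colon E/L\to E$. Since $s(a+L)-a\in L$ for all $a$, there is an $n$ such that $s(a+L)-a$ is within $\eta$ of $I_n$ for every $a\in\F_4$. Let $\pi\colon E\to\B(H)$ have kernel $I_n$. We show that $\pi$ is $\sigma$-approximable, which gives $L=I_n$.

By Stinespring's theorem there is a representation $\rho$ of $E$ on an infinite-dimensional space $K\supset H$ with $\rho(L)=0$ and $R\rho(a)R=\pi(s(a+L))$, where $R$ is the projection onto $H$. Thus $\|R\rho(a)R-\pi(a)\|\le\eta$ for $a\in\F_4$. For $a\in\F_2$ it follows that
\[
\|(1-R)\rho(a)R\|^2=\|R\rho(a^*a)R-R\rho(a^*)R\rho(a)R\|\le3\eta.
\]
Hence the ccp map $\alpha=\pi\oplus(1-R)\rho(\cdot)(1-R)$ satisfies $\|\alpha(a)-\rho(a)\|<\eps/3$ for $a\in\F_2$.

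Let $(e_m,f_m)$ be a cut-off sequence for $\rho$, and consider the ccp maps $\psi_m=e_m\alpha e_m+f_m\rho f_m$. Then $\psi_m\equiv\rho$, and $\psi_m(a)\to\alpha(a)$ strongly for all $a$. By \eqref{eq:cutoff}, for large $m$ we have $\|\psi_m(a)-\rho(a)\|<\eps/3$ on $\F_2$, so $\df(\psi_m)<\eps$. The representation $\rho$ is $\sigma$-approximable, because it vanishes on $L$. By Lemma \ref{lem:patch} with $D=\C$, $p=1$ and $H_1=0$, each such $\psi_m$ is a point-strong limit of $\sigma$-models whose defects have upper limit at most $\eps$. Compressing these models to finite-dimensional subspaces of $H$ shows that $\pi$ is $\sigma$-approximable.
\end{proof}

\begin{remark}
It follows that a separable nuclear algebra with no non-zero compact ideal is quasidiagonal. This is known from the work of Gabe \cite{Gabe}, who proves AF-embeddability by a different method.
\end{remark}

\section{Constructing traces with control on the index map}

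We recall some facts about Cuntz comparison. Let $W(C)$ be the ordered semigroup of Cuntz classes of positive elements in $\bigcup_nM_n(C)$. A bounded positive trace $\tau$ on $C$ induces a homomorphism $\hat\tau\colon K_0(C)\to\R$, and an additive order-preserving map on $W(C)$ given by $d_\tau([a])=\lim_j\tau(a^{1/j})$.

\begin{enumerate}[label=(W\arabic*)]
\item Let $C$ be separable and exact, and let $d\colon W(C)\to[0,\infty)$ be additive and order-preserving. Then there is a bounded positive trace $\tau$ on $C$ with $d_\tau([a])=\sup_{\delta>0}d([(a-\delta)_+])$ for all $a$. Indeed, the right-hand side is a lower semicontinuous dimension function \cite[Proposition 4.1]{Ror}, so it comes from a $2$-quasitrace \cite[Theorem II.2.2]{BH}, which is a trace by exactness (\cite{Haa}, \cite[Remark 2.29(i)]{BlK}).
\item Let $x,y\in W(C)$, with $x$ dominated by a multiple of $y$. If $d(x)<1$ for every additive order-preserving $d\colon W(C)\to[0,\infty]$ with $d(y)=1$, then $(m+1)x\le my$ for some $m\ge1$ \cite[Proposition 2.1]{OPR}.
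\end{enumerate}

The next proposition is the only place where stable finiteness is used.

\begin{proposition}\label{prop:trace}
Let $E$ be separable, nuclear and stably finite, and let $J$ be a non-zero compact ideal. Then there are a full hereditary subalgebra $C\subset J$ and a tracial state $\tau$ on $C$ such that $\hat\tau$ vanishes on $G=\ker(K_0(C)\to K_0(E))$.
\end{proposition}

\begin{proof}
By \eqref{eq:full} there are $h_0\in J_+$ and $t>0$ such that $b=(h_0-2t)_+$ is full in $J$. Put $h=(h_0-t)_+$ and $C=\overline{hJh}$, so that $b=(h-t)_+\in C$. Since $h_0$ lies in the ideal generated by $b$, we have $[h]\le n[b]$ for some $n$. This holds in $W(J)$, hence also in $W(C)$, as $C$ is hereditary. So every element of $W(C)$ is dominated by a multiple of $[b]$. Also, every bounded positive trace $\tau$ on $C$ satisfies
\[
\|\tau\|=d_\tau([h])\le n\,d_\tau([b])\le (n/t)\,\tau(h).
\]
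Therefore the set $\Delta$ of such traces with $\tau(h)=1$ is convex and weak$^*$ compact. For $g\in K_0(C)$ the function $\tau\mapsto\hat\tau(g)$ is affine and continuous on $\Delta$.

Suppose that no $\tau\in\Delta$ vanishes on $G$. By compactness there are $g_1,\dots,g_r\in G$ such that the compact convex set $\{(\hat\tau(g_i))_i:\tau\in\Delta\}\subset\R^r$ misses the origin. Separate it from the origin by a linear functional with integer coefficients, and take a large multiple. We obtain $g\in G$ with
\begin{equation}\label{eq:g}
\hat\tau(g)\ge\|\tau\|\quad\text{for every bounded positive trace $\tau$ on $C$.}
\end{equation}
If $\Delta$ is empty, this holds with $g=0$.

Write $g=[p]-[q]$ with projections $p\in M_k(\widetilde C)$ and $q\in M_k(\C)$. By continuity of $K_0$, we may assume that the entries of $p-q$ lie in the hereditary subalgebra generated by $(h-\delta)_+$, for some $0<\delta\le t$. We may also assume that $p$ and $q$ have a common direct summand $1$. Put $e=\min(h/\delta,1)\in C$, and let it act diagonally on matrices. Then $eb=b$ and $e(p-q)=p-q$. So $e$ commutes with $p$ and $q$, and
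\begin{equation}\label{eq:f}
f(e)p-f(e)q=f(1)(p-q)\qquad(f\in C[0,1]).
\end{equation}
For $0\le s<1$ put $x_s=[(e-s)_+q]$ and $y_s=[(e-s)_+p]$ in $W(C)$. Then $y_s\ge[b]$, and \eqref{eq:f} gives $d_\tau(y_s)=d_\tau(x_s)+\hat\tau(g)$. Let $N=k+2$, choose
\[
0=s_0<s_1'<s_1<\dots<s_N'<s_N<1,
\]
and put $x=[b]+\sum_{i=1}^Nx_{s_i'}$ and $y=\sum_{i=1}^Ny_{s_i}$.

\smallskip\noindent\textbf{Claim 1.} $mx\le my$ for some $m\ge1$.

\smallskip
Since $y\ge[b]$, every element of $W(C)$ is dominated by a multiple of $y$. Let $d$ be as in (W2). Then $d$ is finite and $d([b])>0$. Let $\tau$ be the trace given by (W1). We have $d_\tau\le d$, $d(x_{s_i'})\le d_\tau(x_{s_{i-1}})$, and $0<d([b])\le d_\tau([h])=\|\tau\|$. Using $d_\tau(x_0)\le k\|\tau\|$ and \eqref{eq:g}, we get
\begin{align*}
d(x)&\le(k+1)\|\tau\|+\sum_{i=1}^Nd_\tau(x_{s_i})=(k+1)\|\tau\|+d_\tau(y)-N\hat\tau(g)\\
&\le d(y)-\|\tau\|<1.
\end{align*}
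The claim follows from (W2).

\smallskip\noindent\textbf{Claim 2.} $mN[q]+[b]\le mN[p]$ in $W(\widetilde C)$.

\smallskip
By \eqref{eq:f} we have $(s_i-e)_+q=(s_i-e)_+p$. Let $z_i\in W(\widetilde C)$ be the class of this element. Since $(e-s_i')_++(s_i-e)_+$ is invertible, $[q]\le x_{s_i'}+z_i$. Since $(e-s_i)_+$ and $(s_i-e)_+$ are orthogonal, $y_{s_i}+z_i\le[p]$. Adding $m\sum_iz_i$ to both sides of Claim 1 proves Claim 2.

\smallskip
Since $g\in G$, the projections $p\oplus1_l$ and $q\oplus1_l$ are equivalent over $\widetilde E$ for some $l$. Let $R$ be the direct sum of $mN$ copies of $q\oplus1_l$. By Claim 2, $R\oplus b\precsim R$ over $\widetilde E$. So for $0<\eta<\min\{1,\|b\|\}$ there is a matrix $v=(v_1\ v_2)$ over $\widetilde E$ with
\[
Rv=v,\qquad v^*v=(1-\eta)R\oplus(b-\eta)_+.
\]
Then $(1-\eta)^{-1/2}v_1$ is an isometry in the corner defined by $R$, so it is unitary there by stable finiteness. As $v_1^*v_2=0$, we get $v_2=0$. Hence $(b-\eta)_+=0$, a contradiction.

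Thus some $\tau\in\Delta$ vanishes on $G$, and we normalize it.
\end{proof}

\section{Lifting traces to the ultrapower}

Fix a free ultrafilter $\omega$ on $\mathbb N$. Let $\Qw$ be the norm ultrapower of $\U$, and let $\Jw\subset\Qw$ be the ideal given by the sequences with $\lim_\omega\tr(x_n^*x_n)=0$. The quotient $\Qw/\Jw$ is the tracial ultrapower $\Rw$ of the hyperfinite II$_1$ factor. A bar denotes images modulo $\Jw$, also after tensoring with $\K$. Any finitely many elements of $\Qw$ can be represented by sequences whose $n$-th terms lie in a common unital matrix subalgebra $M_{d_n}\subset\U$. In doing so we may represent projections by projections, and likewise for unitaries and positive contractions.

The following facts are of a standard kind; compare \cite{Sch1}.

\begin{lemma}\label{lem:Q}
\leavevmode
\begin{enumerate}
\item For every separable set $X\subset\Jw$ there is a non-zero projection $p\in\Jw$ with $px=xp=x$ for $x\in X$.
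\item Every separable subset of $\Rw$ is contained in $\bar D$ for some separable unital subalgebra $D\subset\Qw$ with the following properties: both $\bar D$ and $D\cap\Jw$ have divisible $K_0$ and trivial $K_1$, and the trace is injective on $K_0(\bar D)$.
\item Let $y\in\Qw\otimes\K(H)$ be a positive contraction with $\|\bar y\|=1$. Let $p\in\Jw$ be a projection, $Z\subset\Jw\otimes\K(H)$ a finite set, and $0<\eta<1$. Then there is $w\in\Qw\otimes\K(\C,H)$ with $w^*w=p$, $\|w^*yw-p\|\le\eta$, and $zw=0$ for all $z\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Enlarging $X$, we may assume that $C^*(X)\ne0$. Represent a strictly positive contraction of $C^*(X)$ by positive contractions $h_n\in M_{d_n}$. Put $t_n=(\tr(h_n)+1/n)^{1/2}$, and let $p_n$ be the spectral projection of $h_n$ for $[t_n,\infty)$. Then $\tr(p_n)\le t_n$, $\|h_n-p_nh_n\|\le t_n$ and $\lim_\omega t_n=0$. So $p=(p_n)$ works.

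(ii) Working in each coordinate, we see that unitaries over $\Qw$ are exponentials, that $K_0(\Qw)$ is divisible, and that $K_0(\Qw)\to K_0(\Rw)=\R$ is onto. Also $K_1(\Rw)=0$. By the six-term sequence, $K_1(\Jw)=0$ and $K_0(\Jw)=\ker(K_0(\Qw)\to\R)$. This kernel is divisible, because $\R$ is torsion-free.

Choose separable unital subalgebras $D_1\subset D_2\subset\cdots$ of $\Qw$, with $\bar D_1$ containing the given set, so that the following holds for $\bar D_n$ and for $D_n\cap\Jw$. At the next stage, every $K_1$-class becomes zero, every $K_0$-class becomes divisible by all positive integers, and every class of trace zero in $K_0(\bar D_n)$ becomes zero. This is possible because each stage imposes countably many requirements, each of which is met by adjoining countably many elements. By continuity of $K$-theory, the closure $D$ of $\bigcup_nD_n$ is as required.

(iii) Compress $y$ to a finite-dimensional subspace of $H$ to get $y'\in M_k(\Qw)$ with $\|\bar y'\|>1-\eta$. By (i) there is a projection $r\in\Jw$ with $z(r\otimes1)=z$ for $z\in Z$. Represent $y'$, $r$, $p$ by positive contractions $y_n\in M_k(M_{d_n})$ and projections $r_n,p_n\in M_{d_n}$. Let $X_n$ be the spectral subspace of $y_n$ for $[1-\eta,1]$. The trace on $\Rw$ is faithful, so $\lim_\omega\dim(X_n)/d_n>0$. The ranks of $r_n$ and $p_n$ are $o(d_n)$ along $\omega$. So for $\omega$-almost all $n$ there is a partial isometry $w_n$ with $w_n^*w_n=p_n$ and range in $X_n\cap\ker(r_n\otimes1_k)$. Take $w=(w_n)$.
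\end{proof}

The UCT enters through the next lemma, which is the argument of \cite[Section 2 and Theorem 3.4]{BD}. For a representation $\pi$ on $H$, we write $\dot\pi$ for the image of $1\otimes\pi$ in the corona algebra $\M(N\otimes\K(H))/(N\otimes\K(H))$.

\begin{lemma}\label{lem:Kas}
Let $T$ be a separable nuclear UCT algebra, and let $N$ be a separable $C^*$-algebra with $K_0(N)$ divisible and $K_1(N)=0$. Let $\gamma$ be the Busby invariant of an extension with ideal $N\otimes\K(\ell^2)$ and quotient $T$, whose index map $K_1(T)\to K_0(N)$ is zero. Then there is a representation $\pi$ of $T$ on $\ell^2$ such that $\gamma\oplus\dot\pi$ is conjugate to $0\oplus\dot\pi$ by a unitary in $\M(N\otimes\K(\ell^2\oplus\ell^2))$. In particular, $\gamma\oplus\dot\pi$ lifts to a $*$-homomorphism.
\end{lemma}

\begin{proof}
Since $K_*(N)$ is divisible and $K_1(N)=0$, the UCT identifies $\Ext(T,N)=KK^1(T,N)$ with $\Hom(K_1(T),K_0(N))$ via the index map. So $[\gamma]=0$, which means that $\gamma\oplus\gamma_1$ is unitarily equivalent to $\gamma_2$ for some split extensions $\gamma_1,\gamma_2$. Let $\pi$ be faithful, with no non-zero compact operator in its range and with infinite-dimensional null space. Kasparov's theorem (\cite[Theorem 15.12.4]{Bla}, \cite[Theorem 2.3]{BD}) states that $\gamma'\oplus\dot\pi$ is unitarily equivalent to $\dot\pi$ for every split extension $\gamma'$. Hence
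\[
\gamma\oplus\dot\pi\sim\gamma\oplus\gamma_1\oplus\dot\pi\sim\gamma_2\oplus\dot\pi\sim0\oplus\dot\pi.\qedhere
\]
\end{proof}

We apply this twice, first over $\Rw$ and then over $\Jw$.

\begin{proposition}\label{prop:lift}
Let $E$ be separable, nuclear and stably finite, and let $J$ be a non-zero compact ideal such that $E/J$ satisfies the UCT. Then there is an ideal $I\subsetneq J$ with the following property. For every ideal $L\subset I$ such that $E/L$ satisfies the UCT, there are representations $\rho,\pi$ of $E$ on infinite-dimensional spaces $H_1,H_2$, a non-zero projection $p\in\Jw$, and a $*$-homomorphism
\[
\Theta\colon E\to\M(\Qw\otimes\K(H_1\oplus H_2))
\]
such that, if $\chi$ denotes the compression of $\Theta$ to $\Qw\otimes H_1$:
\begin{enumerate}
\item $\rho(J)=0$, $\pi(L)=0$ and $\Theta\equiv(1\otimes\rho)\oplus(p\otimes\pi)$;
\item $\chi(ab)-\chi(a)\chi(b)\in\Jw\otimes\K(H_1)$ for all $a,b\in E$;
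\item $I=\{a\in J:\chi(a)\in\Jw\otimes\K(H_1)\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: representing the trace.} Let $C$, $\tau$ and $G$ be as in Proposition \ref{prop:trace}. Traces on nuclear algebras are amenable \cite[Chapter 6]{BO}, so there is a $*$-homomorphism $\lambda_0\colon C\to\Rw$ that induces $\tau$. Choose $D$ as in Lemma \ref{lem:Q}(ii) with $\lambda_0(C)\subset\bar D$. Then $(\lambda_0)_*(G)=0$ in $K_0(\bar D)$.

The inclusion $\iota\colon C\to J$ induces an isomorphism on $K$-theory, whose inverse is induced by the $J$--$C$ imprimitivity bimodule $X=\overline{JC}$. The algebra $E$ acts on $X$ by left multiplication. Hence it acts on the non-zero, countably generated Hilbert $\bar D$-module $X\otimes_{\lambda_0}\bar D$, and there $J$ acts non-degenerately by compact operators. By Kasparov's stabilization theorem this module is a direct summand of $\bar D\otimes\ell^2$. We obtain a $*$-homomorphism $\lambda\colon E\to\M(\bar D\otimes\K(\ell^2))$ with
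\[
0\ne\lambda(J)\subset\bar D\otimes\K(\ell^2),\qquad(\lambda|_J)_*=(\lambda_0)_*\circ\iota_*^{-1}.
\]

\smallskip\noindent\textbf{Step 2: making it scalar modulo compacts.} The map $\lambda$ induces a Busby invariant on $E/J$. By naturality its index map is $(\lambda|_J)_*\circ\partial$, where $\partial\colon K_1(E/J)\to K_0(J)$ is the index map of $E$. The image of $\partial$ is $\iota_*(G)$, so this composition is zero. By Lemma \ref{lem:Kas}, we can add a scalar representation of $E/J$ to $\lambda$ and conjugate by a unitary to get a $*$-homomorphism
\[
\theta=1\otimes\rho+\kappa\colon E\to\M(\bar D\otimes\K(H_1)),
\]
where $\rho$ is a representation with $\rho(J)=0$, the map $\kappa$ takes values in $\bar D\otimes\K(H_1)$, and $\theta(J)\neq0$. Put $I=J\cap\ker\theta$.

\smallskip\noindent\textbf{Step 3: lifting.} Let $L\subset I$ be an ideal such that $T=E/L$ satisfies the UCT. We regard $\theta$, $\rho$ and $\kappa$ as maps on $T$. Put $N=D\cap\Jw$ and
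\[
S=\{(1\otimes\rho(c)+k,\,c):c\in T,\ k\in D\otimes\K(H_1)\}\subset\M(D\otimes\K(H_1))\oplus T.
\]
This is a split extension with ideal $D\otimes\K(H_1)$ and quotient $T$. Since $\theta$ is a $*$-homomorphism, the condition $\bar k=\kappa(c)$ defines a $C^*$-subalgebra $S_0\subset S$, and we have an exact sequence
\begin{equation}\label{eq:S0}
0\longrightarrow N\otimes\K(H_1)\longrightarrow S_0\longrightarrow T\longrightarrow0.
\end{equation}
The map $K_0(N)\to K_0(D)$ is injective because $K_1(\bar D)=0$, and $K_0(D)\to K_0(S)$ is injective because $S$ splits. Their composition factors through $K_0(S_0)$. So the index map of \eqref{eq:S0} is zero.

Let $\gamma$ be the Busby invariant of \eqref{eq:S0}. Lemma \ref{lem:Kas} gives a representation $\pi$ of $T$ on a space $H_2$ and a $*$-homomorphism $s\colon T\to\M(N\otimes\K(H))$ lifting $\gamma\oplus\dot\pi$, where $H=H_1\oplus H_2$. Let $\mu\colon\M(D\otimes\K(H))\to\M(N\otimes\K(H))$ be the restriction map, which is the identity on $N\otimes\K(H)$. For each $c\in T$ there is then a unique $k(c)\in D\otimes\K(H)$ such that $\overline{k(c)}=\kappa(c)\oplus0$ and such that
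\[
\Theta_0(c):=1\otimes(\rho(c)\oplus\pi(c))+k(c)
\]
satisfies $\mu(\Theta_0(c))=s(c)$. By uniqueness, $\Theta_0$ is linear and preserves adjoints. The element $\Theta_0(cc')-\Theta_0(c)\Theta_0(c')$ lies in $D\otimes\K(H)$. It lies in $N\otimes\K(H)$ because $\theta\oplus(1\otimes\pi)$ is multiplicative, and it is killed by $\mu$ because $s$ is multiplicative. So it is zero, and $\Theta_0$ is a $*$-homomorphism.

Regard $\Theta_0$ as a map $E\to\M(\Qw\otimes\K(H))$. By Lemma \ref{lem:Q}(i), some non-zero projection $p\in\Jw$ acts as a unit on $N$. All blocks of $k(c)$ other than the $(1,1)$ block have coefficients in $N$. So the projection $(1-p)\otimes1_{H_2}$ annihilates $k(c)$ on both sides, and it commutes with the range of $\Theta_0$. Cutting down by its complement gives the $*$-homomorphism
\[
\Theta=\big((1\otimes\rho)\oplus(p\otimes\pi)\big)+k.
\]
This proves (i). Parts (ii) and (iii) hold because $\chi=1\otimes\rho+k_{11}$ with $\bar k_{11}=\kappa$.
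\end{proof}

The summand $p\otimes\pi$ is the cost of the lifting, and we will have to remove it. This is possible because $p$ has trace zero, which leaves a great deal of room inside $\chi$. The following variant of Glimm's lemma makes this precise.

\begin{lemma}\label{lem:room}
In the situation of Proposition \ref{prop:lift}, let $\nu\colon E\to\B(H_\nu)$ be a direct sum of irreducible representations, each of which vanishes on $I$ but not on $J$. For every finite rank projection $P\in\B(H_\nu)$, finite set $\G\subset E$ and $\eta>0$, there is $V\in\Qw\otimes\K(H_\nu,H_1)$ with
\[
V^*V=p\otimes P\qquad\text{and}\qquad\|V^*\chi(a)V-p\otimes P\nu(a)P\|<\eta\quad(a\in\G).
\]
\end{lemma}

\begin{proof}
We may assume that $\G$ is self-adjoint and consists of contractions. Extend $\chi$ and $\nu$ unitally to $\widetilde E$, and add $1$ to $\G$. It is then enough to find $V$ satisfying the inequalities, for arbitrarily small $\eta$. Indeed, given such a $V$, put $V_1=V(p\otimes P)$ and replace $V$ by $V_1(V_1^*V_1)^{-1/2}$, the inverse being taken in the corner defined by $p\otimes P$. If $V$ satisfies the inequalities for a projection $P'$ with $\|P'P-P\|$ small, then $V(1\otimes P)$ satisfies them for $P$ with a slightly larger error. So we may assume that $P=P_1\oplus\dots\oplus P_r$, where $P_l$ acts on the space of the irreducible summand $\nu_l$.

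For each $l$ fix a unit vector $\xi_l$ in that space and an orthonormal basis $(\xi_{l,i})_i$ of the range of $P_l$. The restriction $\nu_l|_J$ is irreducible. So $\varphi_l=\langle\nu_l(\cdot)\xi_l,\xi_l\rangle$ is a pure state of $J$, and Kadison's transitivity theorem gives $b_{l,i}\in J$ with $\nu_l(b_{l,i})\xi_l=\xi_{l,i}$. Let $0<\eta'<1$. By excision of pure states \cite[Theorem 1.4.10]{BO}, there is a positive contraction $c_l\in J$ with $\varphi_l(c_l)=1$ and
\begin{equation}\label{eq:exc}
\big\|c_lb_{l,i}^*ab_{l,j}c_l-\langle\nu_l(a)\xi_{l,j},\xi_{l,i}\rangle c_l^2\big\|<\eta'\qquad(a\in\G,\text{ all }i,j).
\end{equation}
Put $x_{l,i}=\chi(b_{l,i}c_l)$ and $y_l=\chi(c_l^2)$. These lie in $\Qw\otimes\K(H_1)$, since $\rho(J)=0$. Modulo $\Jw$, the map $\chi|_J$ is a $*$-homomorphism with kernel $I$. As $\varphi_l(I)=0$, we get $\|\bar y_l\|=\|c_l^2+I\|=1$.

Use Lemma \ref{lem:Q}(iii) to choose $w_1,\dots,w_r$ in turn, so that $w_l^*w_l=p$, $\|w_l^*y_lw_l-p\|\le\eta'$, and $zw_l=0$ whenever $z$ is one of the elements
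\[
x_{l,i}^*\chi(a)x_{l,j}-\chi(c_lb_{l,i}^*ab_{l,j}c_l),\qquad w_mw_m^*x_{m,i}^*\chi(a)x_{l,j}\qquad(a\in\G,\ m<l).
\]
Elements of the first kind lie in $\Jw\otimes\K(H_1)$ by Proposition \ref{prop:lift}(ii), and those of the second kind do so because $p\in\Jw$.

Let $V$ be the operator whose column at $\xi_{l,i}$ is $x_{l,i}w_l$, and which is zero on $\Qw\otimes(1-P)H_\nu$. The entries of $V^*\chi(a)V$ are $w_m^*x_{m,i}^*\chi(a)x_{l,j}w_l$. They vanish for $m<l$, and for $m>l$ by taking adjoints. For $m=l$ the entry equals $w_l^*\chi(c_lb_{l,i}^*ab_{l,j}c_l)w_l$, which by \eqref{eq:exc} is within $2\eta'$ of $\langle\nu_l(a)\xi_{l,j},\xi_{l,i}\rangle p$. The total error is at most $2\eta'\operatorname{rank}(P)$, and $\eta'$ was arbitrary.
\end{proof}

\section{Stably finite extensions}

We now show that the obstruction ideal vanishes. We start from the map $\Theta$ of Proposition \ref{prop:lift}, which at infinity consists of $\rho$ and a small amount of $\pi$. First we exchange $\pi$ for a representation that occurs abundantly in $\chi$. Then we cancel that representation against a copy of itself inside $\chi$. What remains at infinity is $\rho$, and this can be replaced by a $0$-model.

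\begin{proposition}\label{prop:main}
Let $E$ be separable, nuclear and stably finite, and let $A$ be an ideal such that $E/A$ is quasidiagonal. Suppose that $E/J$ satisfies the UCT for every compact ideal $J$ of $A$, including $J=0$. Then $E$ is quasidiagonal.
\end{proposition}

\begin{proof}
Fix $\F$ and $\eps$ as in Section 3 and put $J=L_0(\F,\eps)$. By Lemma \ref{lem:ideal}(iii) it suffices to show that $J=0$. Suppose that $J\ne0$. By Lemma \ref{lem:ideal}(ii) and Proposition \ref{prop:compact}, $J$ is a compact ideal of $A$. So $E/J$ satisfies the UCT, and Proposition \ref{prop:lift} gives an ideal $I\subsetneq J$.

Take a countable separating family of irreducible representations of $J/I$, extend them to $E$, and let $\sigma\colon E\to\B(H_\sigma)$ be their direct sum. Then $J\cap\ker\sigma=I$, and in particular $\sigma(J)\neq0$. Put $L=L_\sigma(\F,\eps)$. By Lemma \ref{lem:ideal}(i) we have $L\subset I$. By Proposition \ref{prop:compact}, $L$ is a compact ideal of $A$, so $E/L$ satisfies the UCT. Let $\rho,\pi,p,\Theta,\chi$ be given by Proposition \ref{prop:lift} for this $L$, and put $H=H_1\oplus H_2$. Since $\rho(J)=0$ and $\pi(L)=0$,
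\begin{equation}\label{eq:both}
\text{$\rho\oplus0$ is $0$-approximable and $\pi$ is $\sigma$-approximable.}
\end{equation}

We will show that $\sigma$ is $0$-approximable. This contradicts $\sigma(J)\neq0$. Fix a finite rank projection $P\in\B(H_\sigma)$, a finite set $\G\subset E$ and $\delta>0$.

\smallskip\noindent\textbf{Step 1: exchanging $\pi$ for a multiple of $\sigma$.} Apply Lemma \ref{lem:patch} to $\Theta$, using \eqref{eq:both}. We get a ccp map
\[
\Psi=\big((1\otimes\rho)\oplus(p\otimes\sigma')\big)+k,\qquad\df(\Psi)<\eps+\delta,
\]
where $\sigma'$ is a multiple of $\sigma$ on $H_2$, the map $k$ takes values in $\Qw\otimes\K(H)$, and the compression of $\Psi$ to $\Qw\otimes H_1$ is still $\chi$. Let $H_3\subset H_2$ be the essential subspace of $\sigma'$, and let $\sigma_3$ be the restriction of $\sigma'$ to $H_3$. Operators on $H_3$ are extended by zero to $H$.

\smallskip\noindent\textbf{Step 2: removing $\sigma'$.} Choose $0<\eta<\delta$ with $\df(\Psi)+15\eta<\eps+\delta$. Take a term $(e,f)$ of a cut-off sequence for $\sigma_3$ such that
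\begin{equation}\label{eq:ef}
\|e\sigma_3(a)e+f\sigma_3(a)f-\sigma_3(a)\|<\eta,\qquad\|k(a)(1\otimes f)\|<\eta\qquad(a\in\F_2).
\end{equation}
Let $P_3$ be the support projection of $e$. Apply Lemma \ref{lem:room} to $\nu=\sigma_3\oplus\sigma$, the projection $P_3\oplus P$ and the set $\F_2\cup\G$. Restricting the resulting operator to the two summands gives $V_3\in\Qw\otimes\K(H_3,H_1)$ and $V\in\Qw\otimes\K(H_\sigma,H_1)$ with
\[
V_3^*V_3=p\otimes P_3,\qquad V^*V=p\otimes P,\qquad V_3^*V=0,
\]
and
\begin{align}
\|V_3^*\Psi(a)V_3-p\otimes P_3\sigma_3(a)P_3\|&<\eta\qquad(a\in\F_2),\label{eq:V3}\\
\|V^*\Psi(a)V-p\otimes P\sigma(a)P\|&<\delta\qquad(a\in\G).\label{eq:V}
\end{align}
Define
\[
W=V_3(1\otimes e)+p\otimes f\colon\ \Qw\otimes H_3\longrightarrow\Qw\otimes H.
\]
The two summands have orthogonal ranges, so $W^*W=p\otimes(e^2+f^2)=p\otimes1_{H_3}$. Thus $R=WW^*$ is a projection. Put $\Psi'=(1-R)\Psi(\cdot)(1-R)$.

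\smallskip\noindent\textbf{Claim.} The ccp map $\Psi'$ satisfies $\Psi'\equiv1\otimes(\rho\oplus0)$, $V^*\Psi'(\cdot)V=V^*\Psi(\cdot)V$ and $\df(\Psi')<\eps+\delta$.

\smallskip
Since $e$ and $1_{H_3}-f$ have finite rank, $R-p\otimes1_{H_3}$ lies in $\Qw\otimes\K(H)$. This gives the first assertion. The second holds because $W^*V=0$.

For the third, let $a\in\F_2$ and expand $W^*\Psi(a)W$ into four terms. By \eqref{eq:V3} and \eqref{eq:ef}, the diagonal terms are within $\eta$ of $p\otimes e\sigma_3(a)e$ and $p\otimes f\sigma_3(a)f$, respectively. Each cross term has norm less than $\eta$, since $V_3^*\Psi(a)(p\otimes f)=V_3^*k(a)(p\otimes f)$ and $\F_2$ is self-adjoint. Hence
\[
\|W^*\Psi(a)W-p\otimes\sigma_3(a)\|<5\eta\qquad(a\in\F_2).
\]
For $a\in\F$, the Schwarz inequality gives
\[
0\le W^*\Psi(a)^*(1-R)\Psi(a)W\le W^*\Psi(a^*a)W-\big(W^*\Psi(a)W\big)^*\big(W^*\Psi(a)W\big),
\]
so $\|(1-R)\Psi(a)W\|^2\le15\eta$. For $a,b\in\F$ we have
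\begin{align*}
\Psi'(ab)-\Psi'(a)\Psi'(b)={}&(1-R)\big(\Psi(ab)-\Psi(a)\Psi(b)\big)(1-R)\\
&+(1-R)\Psi(a)W\,W^*\Psi(b)(1-R).
\end{align*}
Therefore $\df(\Psi')\le\df(\Psi)+15\eta<\eps+\delta$, which proves the claim.

\smallskip\noindent\textbf{Step 3: removing $\rho$.} Apply Lemma \ref{lem:patch} to $\Psi'$, now with the first Hilbert space equal to zero, the projection equal to $1$, and the $0$-approximable representation $\rho\oplus0$ on $H$. Since $V$ is compact, strict convergence becomes norm convergence after compression by $V$. So the claim and \eqref{eq:V} give a ccp map $\Psi''\colon E\to\Qw\otimes\K(H)$ with
\begin{equation}\label{eq:final}
\df(\Psi'')<\eps+\delta,\qquad\|V^*\Psi''(a)V-p\otimes P\sigma(a)P\|<\delta\quad(a\in\G).
\end{equation}

\smallskip\noindent\textbf{Step 4: passing to a coordinate.} By the Choi--Effros theorem, $\Psi''$ lifts to a ccp map into $\ell^\infty(\U)\otimes\K(H)$, with coordinates $\psi_n\colon E\to\U\otimes\K(H)$. Norms in $\Qw\otimes\K(H)$ are limits along $\omega$ of the norms of the coordinates. Represent $p$ by projections $p_n\in M_{d_n}$, and $V$ by elements $V_n\in M_{d_n}\otimes\K(H_\sigma,H)$. Take the matrix algebras so large that composing $\psi_n$ with the conditional expectation onto $M_{d_n}\otimes\K(H)$ changes it by less than $1/n$ on $\F_2\cup\G$. The resulting maps $\phi_n\colon E\to\K(\C^{d_n}\otimes H)$ are $0$-models.

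Since $p\neq0$, for $\omega$-almost all $n$ there is a unit vector $\zeta_n\in p_n\C^{d_n}$. Define $T_n\colon PH_\sigma\to\C^{d_n}\otimes H$ by $T_n\xi=V_n(\zeta_n\otimes\xi)$. Then $\lim_\omega\|T_n^*T_n-1\|=0$, and \eqref{eq:final} gives
\[
\lim_\omega\df(\phi_n)<\eps+\delta,\qquad\lim_\omega\|T_n^*\phi_n(a)T_n-P\sigma(a)P\|<\delta\quad(a\in\G).
\]
So for some $n$, the model $\phi_n$ and the isometry $T_n(T_n^*T_n)^{-1/2}$ meet the requirements of Definition \ref{def:approx}. Thus $\sigma$ is $0$-approximable, which is the desired contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Quasidiagonal algebras are stably finite. Conversely, suppose that $E$ is stably finite, and consider the exact sequence
\[
0\longrightarrow A\otimes\U\longrightarrow E\otimes\U\longrightarrow B\otimes\U\longrightarrow0.
\]
The middle algebra is separable and nuclear. It is stably finite, being an increasing limit of matrix algebras over $E$. It satisfies the UCT because the other two terms do. The quotient $B\otimes\U$ is quasidiagonal. Every compact ideal of $A\otimes\U$ has the form $J\otimes\U$ for a compact ideal $J$ of $A$. It therefore satisfies the UCT, and so does $(E\otimes\U)/(J\otimes\U)$. By Proposition \ref{prop:main}, $E\otimes\U$ is quasidiagonal, and hence so is its subalgebra $E$.
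\end{proof}

\begin{proof}[\textbf{Proof of Corollaries \ref{cor:BK} and \ref{cor:examples}}]
Let $A\in\Nc$ be stably finite. Theorem \ref{thm:main} with $B=0$ shows that $A$ is quasidiagonal. By \cite[Proposition 4.6]{BD}, $A$ has the $K_0$-embedding property if and only if every stably finite extension with ideal $A\otimes\K$ and a separable, nuclear, quasidiagonal UCT quotient is quasidiagonal. This holds by Theorem \ref{thm:main}, since $A\otimes\K\in\Nc$. If all separable nuclear algebras satisfy the UCT, then they all lie in $\Nc$, and both conjectures follow. This proves Corollary \ref{cor:BK}. Corollary \ref{cor:examples} follows from it and Corollary \ref{cor:Y}.
\end{proof}

\end{document}
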